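\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}

\newcommand{\F}{\mathbb F}
\newcommand{\Ree}{{}^2G_2}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\pw}[2]{[[#1^{#2}]]}

\begin{document}

\title[Presentations of the Ree groups]
{Presentations of finite simple groups:\\ the Ree groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 20D06, 20F05; Secondary 05C50}

\begin{abstract}
Every simple Ree group $\Ree(q)$ has a presentation with $3$ generators, at
most $37$ relations and bit-length $O(\log q)$. This removes the only exception
from the theorem of Guralnick, Kantor, Kassabov and Lubotzky that $49$ relations
and bit-length $O(\log n+\log q)$ suffice for a finite simple group of Lie type
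of rank $n$ over $\F_q$. When $q\ge 3^{11}$, two explicit Steinberg relations
for $\Ree(q)$ imply all the others.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{GKKL1} Guralnick, Kantor, Kassabov and Lubotzky found short
presentations, with boundedly many relations, for the finite simple groups of
Lie type other than the Ree groups $\Ree(q)$. In \cite{GKKL2} they brought the
number of relations down to $80$, and in the published version \cite{GKKL3} of
that paper down to $49$. The Ree groups are excluded each time. The purpose of
this paper is to remove that exception without increasing any of the constants.

\begin{main}\label{A}
Every nonabelian finite simple group of Lie type, of rank $n$ over $\F_q$, has a
presentation with at most $9$ generators, at most $49$ relations and bit-length
$O(\log n+\log q)$. It also has a presentation with $2$ generators and at most
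$51$ relations.
\end{main}

(The Tits group is regarded as sporadic.) For all families but one this is
proved in \cite{GKKL3}, and we do not improve the bounds for those families. The
remaining family turns out to need fewer relations than the general bound
allows:

\begin{main}\label{B}
Let $q=3^{2e+1}\ge27$.
\begin{itemize}
\item[(a)] $\Ree(q)$ has a presentation with $3$ generators, at most $37$
relations and bit-length $O(\log q)$. If $q\ge3^{11}$ then $27$ relations
suffice.
\item[(b)] $\Ree(q)$ has a presentation with a bounded number of generators and
relations and word length $O(\log q)$.
\end{itemize}
\end{main}

The closest earlier work is that of Hulpke, Kassabov, Seress and Wilson, who
have announced in lectures that the Ree groups have bounded presentations and
short presentations \cite{HKSW}. According to \cite{GKL}, this work had not
appeared in print by August 2026. We have seen only the abstract \cite{HKSW}. It
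gives no constant, and it describes a proof that finds $\F_q$-points on certain
varieties by means of algebraic geometry over rings with an endomorphism.
Priority for the qualitative statements belongs to those authors. What is
proved here beyond them is a small explicit bound valid for \emph{every} $q$,
together with logarithmic length, as Theorem~\ref{A} requires, and the following
more precise result.

The Steinberg presentation \cite{St2} of $\Ree(q)$ consists of a presentation of
a Borel subgroup $B=UH$, relations saying that an involution $t$ inverts $H$,
and $q^3-1$ \emph{Steinberg relations} $tut=u_1h_0tu_2$, one for each
$1\ne u\in U$. In the coordinates of Section~\ref{prelim}, two of these are
\begin{align}
t\,(0,0,1)\,t&=(1,1,-1)\;t\;(1,0,-1),\label{S1}\\
t\,(1,0,0)\,t&=(1,0,0)\;h(-1)\;t\;(-1,-1,0).\label{S2}
\end{align}

\begin{main}\label{C}
If $q\ge3^{11}$, then all Steinberg relations other than \eqref{S1} and
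\eqref{S2} can be omitted from the Steinberg presentation of $\Ree(q)$. If
\eqref{S2} is omitted as well, then the group presented is $\Ree(q)\times C_2$.
For every $q\ge27$, at most $17$ Steinberg relations suffice.
\end{main}

This is an analogue of Suzuki's theorem that one Steinberg relation suffices for
${}^2B_2(q)$ \cite{Suz}, and of the theorem of Hulpke and Seress that seven
suffice for $\mathrm{PSU}(3,q)$ \cite{HS}.

Theorem~\ref{B}(b) supplies the missing case of \cite[Theorem~A]{GKKL1}.
Moreover, by \cite{BGKLP}, presentations of length $O((\log|G|)^2)$ for all
finite simple groups yield presentations of length $O((\log|G|)^3)$ for all
finite groups. With the classification of the finite simple groups we therefore
obtain the following. Its second assertion is the Short Presentation Conjecture,
which also follows from the results announced in \cite{HKSW}.

\begin{maincor}\label{D}
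Every nonabelian finite simple group of rank $n$ over $\F_q$ has a presentation
with a bounded number of generators and relations and word length
$O(\log n+\log q)$. Every finite group $G$ has a presentation of length
$O((\log|G|)^3)$.
\end{maincor}

We do not derive the omitted Steinberg relations one at a time. A group defined
by some of them acts on a cover of the complete graph on $q^3+1$ points, and the
Steinberg relations that hold in it correspond to the triangles that lift.
Section~\ref{triangles} uses Suzuki's argument to lift a proportion of about
$1/q$ of all triangles, and estimates the eigenvalues of the resulting vertex
links. In Section~\ref{criterion} we deduce by Garland's method that it is
enough to lift a proportion of about $q^{-2/3}$. In Section~\ref{large} an
intersection number on the flag variety of $G_2$ shows that about $1/768$ of all
triangles lift. This leaves four fields, which are treated in
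Section~\ref{small}. The Borel subgroup is presented in Section~\ref{borel}, and
the relations are counted in Section~\ref{count}. No computer calculations are
used.

\section{Preliminaries}\label{prelim}

Groups act on the right, $g^h=h^{-1}gh$ and $[g,h]=g^{-1}g^h$. Throughout,
$$q=3^d,\qquad d=2e+1\ge3,\qquad \theta=3^{e+1}.$$
Thus $\lambda^{\theta^2}=\lambda^3$ for $\lambda\in\F_q$. Since
$\theta^2\equiv3\pmod{q-1}$, we have $\gcd(\theta+2,q-1)=1$ and
$\gcd(\theta\pm1,q-1)=2$. Also $-1$ is a nonsquare in $\F_q$.

\smallskip\noindent{\bf Lengths.}
We follow \cite{GKKL1,GKKL2}. The \emph{word length} of a presentation is the
number of generators plus the total length of the relators. Its
\emph{bit-length} is computed in the same way, except that exponents are written
in binary. Given group elements $u,h$ and a polynomial
$g=\sum_0^m g_iX^i\in\F_3[X]$ with $g_i\in\{0,1,2\}$, put
\begin{equation}\label{horner}
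\pw ug=u^{g_0}(u^{g_1})^h\cdots(u^{g_m})^{h^m}
=u^{g_0}h^{-1}u^{g_1}h^{-1}\cdots h^{-1}u^{g_m}h^m .
\end{equation}
The second expression (``Horner's Rule'' in \cite{GKKL1}) has length $O(m)$ in
$u$ and $h$.

\smallskip\noindent{\bf Abelian subgroups.}
The next device goes back to Baumslag \cite{Bau} and to Campbell, Robertson and
Williams \cite{CRW}.

\begin{lemma}\label{baumslag}
If $[h,k]=[u,u^h]=1$ and $u^k=(uu^h)^{\pm1}$, then $\gen{u^{\gen h}}$ is
abelian.
\end{lemma}

\begin{proof}
Put $u_i=u^{h^i}$, and suppose that $[u_i,u_j]=1$ whenever $|i-j|\le r$, where
$r\ge1$. Conjugating $[u_0,u_r]=1$ by $k$ shows that $u_0u_1$ commutes with
$u_ru_{r+1}$. So does $u_1$, and hence so does $u_0$. Therefore
$[u_0,u_{r+1}]=1$, and induction applies.
\end{proof}

\noindent{\bf The Ree groups.}
We use Tits' description of $G=\Ree(q)$ \cite{Ti}, \cite[Theorem~1.1]{DW}. Let
$U=\F_q^3$, with multiplication
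$$(a,b,c)(a',b',c')=(a+a',\ b+b'+aa'^\theta,\ c+c'+ab'-ba'-aa'^{\theta+1}),$$
so that $(a,b,c)^{-1}=(-a,-b+a^{\theta+1},-c)$. The group
$H=\{h(\lambda)\mid\lambda\in\F_q^*\}$ acts by
$(a,b,c)^{h(\lambda)}=(\lambda a,\lambda^{\theta+1}b,\lambda^{\theta+2}c)$, and
$B=U\rtimes H$. Put
\begin{align*}
p_4&=a^2b-ac+b^\theta-a^{\theta+3},\\
p_5&=a^\theta b^\theta-c^\theta+ab^2+bc-a^{2\theta+3},\\
p_6&=ap_5+bp_4+c^2 .
\end{align*}
The group $B$ acts on $\Omega=U\cup\{\infty\}$, fixing $\infty$, with $U$ acting
by right multiplication. As a point of $\Omega$, the identity of $U$ is written
$0$. The involution $t$ interchanges $\infty$ and $0$, and sends any other point
$(a,b,c)$ to $(-p_5/p_6,-p_4/p_6,-c/p_6)$. Then $G=\gen{B,t}$ is $2$-transitive
on $\Omega$, with $G_\infty=B$ and $G_{\infty,0}=H$, and $t$ inverts $H$.

To check \eqref{S1}, evaluate both sides at $\infty$, $0$ and $(-1,0,1)$. For
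\eqref{S2} use $\infty$, $0$ and $(-1,1,0)$. In each case only the identity
fixes the three points.

The center of $U$ is $Z=\{(0,0,c)\}$. The derived group $U'=\{(0,b,c)\}$ is
elementary abelian, is the Frattini subgroup of $U$, and contains all elements
of order $3$ in $U$. Every involution of $G$ fixes $q+1$ points \cite{Wa}. The
Schur multiplier of $G$ is trivial \cite{AG}.

\begin{lemma}\label{modules}
If $Z$ fixes no nonzero vector of a finite-dimensional complex $B$-module, then
the dimension of that module is divisible by $q(q-1)$.
\end{lemma}

\begin{proof}
The group $H$ is transitive on the nontrivial characters of $Z$, and
$(0,b,c)^{(a,0,0)}=(0,b,c+ab)$. Hence $B$ is transitive on the $q(q-1)$
characters of $U'$ that are nontrivial on $Z$.
\end{proof}

\section{The Borel subgroup}\label{borel}

\begin{proposition}\label{Bprop}
$B$ has a presentation with $2$ generators, $16+\min(7,d-1)$ relations and
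bit-length $O(\log q)$. Every element of $U$ has word length $O(\log q)$ in
these generators.
\end{proposition}

\begin{proof}
Let $\zeta$ generate $\F_q^*$. We use the elements
$$h=h(\zeta),\quad x=(1,-1,0),\quad y=[x,x^h]\in U'\setminus Z,\quad
z=x^3=(0,0,-1).$$
Each $h(\lambda)$ is regarded as a power of $h$, and
$x_\lambda=x^{h(\lambda)}=(\lambda,-\lambda^{\theta+1},0)$. Multiplying out, we
find that
\begin{equation}\label{twisted}
x_\mu x_\lambda x_\mu\in x_{\lambda-\mu}Z\quad(\lambda\ne\mu),
\qquad x^{-1}=x_{-1}.
\end{equation}

Each of $\zeta$, $\zeta^{\theta+1}$, $\zeta^{\theta+2}$ generates the field
$\F_q$. Let $m_1,m_2,m_3$ be their minimal polynomials over $\F_3$. Every
element of $U$ has a \emph{normal form} $\pw x{g_1}\pw y{g_2}\pw z{g_3}$ with
$\deg g_i<d$, which proves the last assertion of the proposition. Choose $k$,
$l$ and a sign such that
$$1+\zeta^{\theta+2}=\zeta^{k(\theta+2)},\qquad
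1+\zeta^{\theta+1}=\pm\zeta^{l(\theta+1)}.$$
Below, $w\equiv w'$ abbreviates the relation $w=w'\pw zg$, where $g$ is the
polynomial of degree less than $d$ that makes this true in $B$.

\smallskip\noindent{\bf Generators:} $x,h$ (with $y$ and $z$ standing for the
above words).

\smallskip\noindent{\bf Relations:}
\begin{enumerate}
\item $h^{q-1}=1$.
\item $z^3=1$, \ $zz^h=z^hz=z^{h^k}$, \ $\pw z{m_3}=1$.
\item $x_{\zeta+1}\equiv x^{-1}x^hx^{-1}$, \ $x_{\zeta-1}\equiv xx^hx$, \
$x_{\zeta^2-\zeta-1}\equiv x_{\zeta+1}x^{h^2}x_{\zeta+1}$.
\item $[x^{h^i},z]=1$ for $1\le i\le\min(7,d-1)$.
\item $y^3\equiv1$, \ $yy^h\equiv y^hy\equiv(y^{\pm1})^{h^l}$, \
$\pw y{m_2}\equiv1$.
\item $[x^{h^i},y]\equiv1$ for $0\le i\le2$.
\item $\pw x{m_1}\equiv\pw y{g_0}$, for the appropriate $g_0$ of degree less
than $d$.
\end{enumerate}
\smallskip

The number of relations and the bit-length are as stated. The relations hold in
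$B$; for (3) use \eqref{twisted}. So the presented group $\hat B$ maps onto $B$,
and we bound its order in three steps.

\smallskip
1. \emph{The group $\hat Z=\gen{z^{\gen h}}$.}
By (2) and Lemma~\ref{baumslag}, $\hat Z$ maps isomorphically onto $Z$. We
identify it with $\F_q$ so that $z=1$. Then $h(\lambda)$ acts on it as
multiplication by $\lambda^{\theta+2}$.

Let $\mathcal M$ be the multiplicative monoid of polynomials generated by $X$,
$X+1$, $X-1$ and $X^2-X-1$. We claim that, if $g\in\mathcal M$ has degree $j$,
then for all $\lambda\in\F_q^*$
\begin{equation}\label{window}
x_{\lambda g(\zeta)}\in M_j\,x_{\lambda\zeta^j}\,M_j,\quad\text{where }
M_j=\gen{\hat Z,\,x_\lambda,x_{\lambda\zeta},\dots,x_{\lambda\zeta^{j-1}}}.
\end{equation}
For the generators of $\mathcal M$ this follows by conjugating (3) by
$h(\lambda)$. Suppose that it holds for $g$ and $g'$, of degrees $j$ and $j'$.
Then $x_{\lambda\zeta^ig'(\zeta)}$ lies in $M_{j+j'}$ if $0\le i<j$, and in
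$M_{j+j'}\,x_{\lambda\zeta^{j+j'}}M_{j+j'}$ if $i=j$. Applying \eqref{window}
for $g$, with $\lambda g'(\zeta)$ in place of $\lambda$, proves it for $gg'$.

\smallskip
2. \emph{$x$ centralizes $\hat Z$.}
Let $\Lambda=\{\lambda\mid[x_\lambda,z]=1\}$. Then $\lambda\in\Lambda$ if and
only if $\lambda^{-(\theta+2)}$ lies in the additive group $C_{\hat Z}(x)$. In
particular $\Lambda=-\Lambda$. Since $z=x^3$, we have $1\in\Lambda$. If $d\le7$,
then (4) shows that $C_{\hat Z}(x)$ contains a basis of $\hat Z$. So assume that
$d>7$, in which case $1,\zeta,\dots,\zeta^7\in\Lambda$.

Let $\mathcal P$ consist of the nine polynomials $g_0+g_1X+g_2X^2\in\F_3[X]$
with $g_0-g_1-g_2=1$. Up to sign they are
$$1,\ \ X,\ \ X^2,\ \ X-1,\ \ (X\pm1)^2,\ \ X^2+X,\ \ X^2-1,\ \ X^2-X-1,$$
so each divides the polynomial $L=(X^3-X)^2(X^2-X-1)$ of degree $8$. On the
affine plane $\mathcal P$ over $\F_3$, the function
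$g\mapsto g(\zeta)^{\theta+2}=g(\zeta^\theta)g(\zeta)^2$ is a polynomial of
degree at most $3$. Every monomial of degree less than $4$ sums to $0$ over
$\F_3^2$, so that
\begin{equation}\label{nine}
\sum_{g\in\mathcal P}g(\zeta)^{\theta+2}=0 .
\end{equation}

Suppose that $\lambda,\lambda\zeta,\dots,\lambda\zeta^7\in\Lambda$. For
$1\ne g\in\mathcal P$, one of $\pm L/g$ is a member of $\mathcal M$ of degree at
most $7$, and hence $\lambda L(\zeta)/g(\zeta)\in\Lambda$ by \eqref{window}. Now
\eqref{nine} gives $\lambda L(\zeta)\in\Lambda$, and \eqref{window} for $L$
gives $\lambda\zeta^8\in\Lambda$. By induction $\Lambda=\F_q^*$. In particular,
$\hat Z$ is normal in $\hat B$.

\smallskip
3. \emph{The other two layers.}
Work modulo $\hat Z$. By (5) and Lemma~\ref{baumslag}, $Y=\gen{y^{\gen h}}$ is a
copy of $\F_q$ on which $h(\lambda)$ acts as $\lambda^{\theta+1}$. We have
$$1+\zeta^{\theta+1}+(\zeta+1)^{\theta+1}+(\zeta-1)^{\theta+1}=0 .$$
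Hence the induction in Step 2 can be repeated with $y$ in place of $z$, with
$\mathcal P=\{1,X,X+1,X-1\}$ and $L=X^3-X$, starting from (6). It shows that $x$
centralizes $Y$.

Finally, factor out $Y$ as well. Then $x^3=[x,x^h]=1$, and $x_{\zeta+1}=xx^h$ by
(3). By Lemma~\ref{baumslag} and (7), $\gen{x^{\gen h}}$ now has order at most
$q$.

\smallskip
Thus the normal closure of $x$ in $\hat B$ has order at most $q^3$, and
$|\hat B|\le|B|$ by (1).
\end{proof}

\section{Triangles}\label{triangles}

\subsection{Covers}
Let $J$ be the group obtained from $B$ by adjoining a generator $t$, subject to
$t^2=1$, $h^t=h^{-1}$ and \eqref{S1}. By a \emph{cover} we mean a quotient
$\Gamma$ of $J$ through which the natural map $J\to G$ factors. We write $K$ for
the kernel of $\Gamma\to G$. The groups $B$ and $\gen{H,t}$ embed in every
cover, because they embed in $G$.

\begin{lemma}\label{perfect}
In a cover $\Gamma$, the normal closure $\Gamma^0$ of $Z$ is $\gen{U,U^t}$. It
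is perfect and has index at most $2$. If \eqref{S2} holds in $\Gamma$, then
$\Gamma^0=\Gamma$.
\end{lemma}

\begin{proof}
Modulo $\Gamma^0$, relation \eqref{S1} places $t$ in the image of the $3$-group
$U$. Hence $t\in\Gamma^0$, and then $\Gamma^0$ contains $h^2$ and $U=[U,h^2]$.
Since $\gen{U,U^t}$ is normalized by $B$ and $t$, it is $\Gamma^0$. It is
perfect because $Z=[Z,h^2]$. Finally, \eqref{S2} places $h(-1)$ in $\Gamma^0$,
and $H=\gen{h^2,h(-1)}$.
\end{proof}

We use the usual geometric interpretation of such presentations (compare
\cite{Br}). Let $\tilde\Omega$ be the graph whose vertices are the cosets $Bg$,
$g\in\Gamma$, and whose edges are the pairs $\{Bg,Btg\}$. It is connected, and
the neighbors of $B$ are the $q^3$ cosets $Btu$, $u\in U$. The group $K$ acts
freely on the vertices, and $\tilde\Omega\to\tilde\Omega/K=\Omega$ is a covering
of the complete graph on $\Omega$. The stabilizer of the ordered edge $(B,Bt)$
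is $H$.

A \emph{triangle} is a $3$-subset of $\Omega$. It is \emph{closed} if it lifts
to a triangle of $\tilde\Omega$. This property is $G$-invariant, and
$\{\infty,0,u\}$ is closed if and only if $tut\in BtB$ in $\Gamma$, that is, if
and only if the Steinberg relation for $u$ holds in $\Gamma$. Put
$$D=\{u\in U\mid u\ne1\text{ and }\{\infty,0,u\}\text{ is closed}\},\qquad
\delta=\delta(\Gamma)=|D|/q^3 .$$
Then $\{\infty,u,u'\}$ is closed if and only if $u'u^{-1}\in D$. Note that
\begin{equation}\label{tetra}
\text{\emph{if three faces of a tetrahedron are closed, then so is the fourth.}}
\end{equation}
Indeed, lift the vertex common to the three faces. Its neighbors over the other
three vertices are pairwise adjacent.

\subsection{Special triangles}
Call a triangle \emph{special} if it lies in a $G$-image of $\{\infty\}\cup Z$.
For $a\ne0$ and $\xi\in\F_q$ put
\begin{align*}
\Delta_a(\xi)&=(\xi-a)^{\theta+2}-\xi^{\theta+2}
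=a\xi^{\theta+1}+a^2\xi^\theta-a^\theta\xi^2-a^{\theta+1}\xi-a^{\theta+2},\\
s(a,\xi)&=(a,\ a\xi^\theta,\ \Delta_a(\xi)).
\end{align*}
Let $S_0$ be the set of all $s(a,\xi)$, and let $S=S_0\cup(Z\setminus\{1\})$.
Thus $S_0$ has exactly one element in each coset of $Z$ outside $U'$, and
$|S|=q^2-1$. The next lemma is the analogue of Suzuki's argument \cite{Suz}.

\begin{lemma}\label{special}
Every special triangle is closed. The triangle $\{\infty,u,u'\}$ is special if
and only if $u'u^{-1}\in S$.
\end{lemma}

\begin{proof}
By \eqref{S1} and the action of $H$, we have $Z\setminus\{1\}\subseteq D$. The
first assertion now follows from \eqref{tetra}.

Put $f(\lambda)=(\lambda,0,-\lambda^{\theta+2})$. Since $t$ sends $(0,0,c)$ to
$f(c^{\theta-2})$ for $c\neq 0$, it sends $\{\infty\}\cup Z$ to
$\{\infty\}\cup f(\F_q)$. Both sets are $H$-invariant, and the group $Z$ is
transitive on the subset $Z$. So the $G$-images of $\{\infty\}\cup Z$ that
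contain $\infty$ are the sets $\{\infty\}\cup Zu$ and $\{\infty\}\cup f(\F_q)u$
with $u\in U$. It remains to observe that
\begin{equation}\label{difference}
f(\lambda)f(\mu)^{-1}=s(\lambda-\mu,-\mu)\qquad(\lambda\ne\mu).\qedhere
\end{equation}
\end{proof}

A special triangle is \emph{singular} if it is a $G$-image of
$\{(0,0,c)\mid c\in\F_3\}$. The stabilizer of that set induces $S_3$ on it, and
$t$ sends it to $\{\infty,f(1),f(-1)\}$. Hence, by \eqref{difference},
$\{\infty,u,u'\}$ is singular if and only if $u'u^{-1}=s(a,-a)$ for some $a$.

For $u=(a,b,c)$ write $\bar u=(a,b)\in\F_q^2$.

\begin{lemma}\label{counting}
Consider the pairs $(s,s')\in S_0\times S_0$ such that $ss'^{-1}\in S_0$.
\begin{itemize}
\item[(i)] For exactly $q(q-1)(q-2)$ of them, $\bar s$ and $\bar s'$ are
linearly dependent.
\item[(ii)] For at most $q^2(q-1)$ of them, $\bar s$ and $\bar s'$ are linearly
independent.
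\item[(iii)] For at least $(q-1)(q-3)(q-12)$ of them, $\bar s$ and $\bar s'$ are
linearly independent and none of $s$, $s'$, $ss'^{-1}$ has the form $s(a,-a)$.
\end{itemize}
\end{lemma}

\begin{proof}
Using $H$, we may assume that $s'=s(1,\eta)$ and multiply our counts by $q-1$.
Let $s=s(a,\xi)$, where necessarily $a\ne0,1$. There are unique $\alpha,r,\rho$
such that
$$a=\alpha^\theta,\qquad \xi=r+\rho,\qquad \eta=r+\alpha\rho .$$
The vectors $\bar s,\bar s'$ are dependent if and only if $\rho=0$. We have
$$ss'^{-1}=\big(a-1,\ (a-1)(r-1)^\theta,\
\Delta_a(\xi)-\Delta_1(\eta)+a(1-a)\rho^\theta\big).$$
This is in $S_0$ if and only if its last coordinate equals
$\Delta_{a-1}(r-1)=\Delta_a(r)-\Delta_1(r)$. Since $a^\theta=\alpha^3$,
\begin{align*}
\Delta_a(\xi)-\Delta_a(r)&=ar^\theta\rho+ar\rho^\theta+a\rho^{\theta+1}
+a^2\rho^\theta+\alpha^3r\rho-\alpha^3\rho^2-a\alpha^3\rho,\\
\Delta_1(\eta)-\Delta_1(r)&=\alpha r^\theta\rho+ar\rho^\theta
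+a\alpha\rho^{\theta+1}+a\rho^\theta+\alpha r\rho-\alpha^2\rho^2-\alpha\rho .
\end{align*}
Therefore $ss'^{-1}\in S_0$ if and only if either $\rho=0$, which gives (i), or
\begin{equation}\label{additive}
(a-\alpha)r^\theta+a(1-\alpha)\rho^\theta
+\alpha(\alpha-1)\big((\alpha+1)r-\alpha\rho\big)=a\alpha^3-\alpha .
\end{equation}

For fixed $\alpha$, the left side of \eqref{additive} is $\ell_1^\theta+\ell_2$
for linear forms $\ell_1,\ell_2$ in $(r,\rho)$. These forms are independent when
$\alpha\notin\F_3$, because
$$\det\begin{pmatrix}a-\alpha&a(1-\alpha)\\ a+1&-a\end{pmatrix}
=a(a-1)(\alpha+1)\ne0 .$$
In that case \eqref{additive} has exactly $q$ solutions, one for each value of
$\ell_1$. At most $3$ of them lie on any affine line, since an equation
$c_1X^\theta+c_2X=c_3$ with $(c_1,c_2)\ne(0,0)$ has at most $3$ roots in $\F_q$.
The pairs excluded in (iii) lie on the four lines $\rho=0$, $\xi=-a$, $\eta=-1$
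and $r-1=1-a$. This proves (iii).

If $\alpha=-1$, then \eqref{additive} reads $\rho^\theta-\rho=-1$ and has at
most $3q$ solutions $(r,\rho)$. As $(q-3)q+3q=q^2$, this proves (ii).
\end{proof}

\subsection{Eigenvalues}
Define a self-adjoint operator on $\ell^2(U)$ by
$(T\varphi)(u)=\sum_{s\in S}\varphi(su)$. From now on let
$$\beta=q^{1/3}+\tfrac12 .$$

\begin{lemma}\label{eigen}
On the orthogonal complement of the constant functions, all eigenvalues of $T$
have absolute value at most $q\beta-1$.
\end{lemma}

\begin{proof}
Define $T_0$ in the same way as $T$, using $S_0$. On $Z$-invariant functions,
$T_0$ is the adjacency operator of a complete multipartite graph with $q$ parts
of size $q$, and $T=T_0+q-1$. There the eigenvalues of $T$ are $q^2-1$ (on the
constants only), $q-1$ and $-1$.

Let $E$ be the orthogonal complement of the $Z$-invariant functions. It has
dimension $q^2(q-1)$, and $T=T_0-1$ on it. The group $B$ acts on $E$ and
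commutes with $T_0$. By Lemma~\ref{modules}, the eigenvalues of $T_0$ on $E$ can
be listed as $q\tau_1,\dots,q\tau_q$, each repeated $q(q-1)$ times. By
\eqref{difference}, $T_0+q=M^*M$, where
$(M\varphi)(u)=\sum_\lambda\varphi(f(\lambda)u)$. Hence $\tau_i\ge-1$.

Let $N_j$ and $N_j'$ be the numbers of $j$-tuples from $S_0$ whose product is
$1$ or lies in $Z$, respectively. The trace of $T_0^j$ on $E$ is
$$q^{j+1}(q-1)\sum_i\tau_i^j=q^3N_j-q^2N_j' .$$
Here $N_1=N_1'=0$, $N_2=N_2'=q(q-1)$ and $N_3'=q^2(q-1)(q-2)$, while
$N_3\le q(q-1)(q-2)+q^2(q-1)$ by Lemma~\ref{counting}. Thus $\sum\tau_i=0$,
$\sum\tau_i^2=q-1$ and $\sum\tau_i^3\le q$, so that
$$\sum_i(\tau_i+1)(\tau_i-1)^2\le q+1 .$$
All terms are nonnegative, and
$(\beta+1)(\beta-1)^2=q+\frac12q^{2/3}-\frac54q^{1/3}+\frac38>q+1$ since
$q\ge27$. Hence $-1\le\tau_i<\beta$ for all $i$.
\end{proof}

\section{A finiteness criterion}\label{criterion}

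The first paragraph of the following proof is Garland's method \cite{Ga}, in the
form used in \cite{Zu,BS,Op}. It bounds the spectrum of $\tilde\Omega$ from
above. We compare this with the lower bound provided by the closed triangles.

\begin{proposition}\label{crit}
Let $\Gamma$ be a cover with
$$\delta(\Gamma)\ge\delta_*:=\frac\beta{q-\beta}.$$
Then $\Gamma^0$ maps isomorphically onto $G$.
\end{proposition}

\begin{proof}
Let $A$ be the operator on $\ell^2(\tilde\Omega)$ that averages a function over
the $q^3$ neighbors of each vertex. For $\varphi\in\ell^2(\tilde\Omega)$ and a
vertex $v=Bg$ (with $g$ chosen once and for all), define $\varphi_v\in\ell^2(U)$
by $\varphi_v(u)=\varphi(Btug)$. Put $\lambda=(q\beta-1)/(q^2-1)$. By
Lemma~\ref{eigen},
$$\frac{\gen{T\varphi_v,\varphi_v}}{q^2-1}\le
\lambda\|\varphi_v\|^2+(1-\lambda)q^3|(A\varphi)(v)|^2 .$$
By Lemma~\ref{special}, each edge of $\tilde\Omega$ lies in exactly $q^2-1$
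lifts of special triangles. So summing over $v$ and dividing by $q^3$ gives
$$\gen{A\varphi,\varphi}\le\lambda\|\varphi\|^2+(1-\lambda)\|A\varphi\|^2 .$$
In other words, $(1-A)\big(\lambda-(1-\lambda)A\big)\ge0$. Hence the spectrum of
$A$ lies in $[-1,\mu]\cup\{1\}$, where
$$\mu=\frac\lambda{1-\lambda}=\delta_*-\frac1{q(q-\beta)}>0 .$$

Let $\nu$ be the spectral measure of $A$ at the characteristic function of a
vertex. Since $\tilde\Omega$ is connected, $\nu(\{1\})=1/|\tilde\Omega|$, which
means $0$ if $\tilde\Omega$ is infinite. Counting closed walks, we have
$\int X^2\,d\nu=q^{-3}$ and $\int X^3\,d\nu=\delta q^{-3}$. Therefore
$$\frac1{q^4(q-\beta)}\le\frac{\delta-\mu}{q^3}=\int X^2(X-\mu)\,d\nu
\le\frac1{|\tilde\Omega|}.$$
As $|\tilde\Omega|=(q^3+1)|K|$, it follows that $|K|<q(q-1)$.

Now $B$ permutes the elements of $K$ by conjugation. By Lemma~\ref{modules}, $Z$
acts trivially on the permutation module. So $Z$, and hence $\Gamma^0$,
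centralizes $K$. By Lemma~\ref{perfect}, $\Gamma^0$ is a perfect central
extension of $G$, and the Schur multiplier of $G$ is trivial.
\end{proof}

\section{Large fields}\label{large}

Lemma~\ref{counting}(iii) provides about as many tetrahedra with three special
faces as there are triangles in $\Omega$. We show that no triangle is the fourth
face of too many of them.

\begin{proposition}\label{dense}
In every cover, $|D|\ge(q-1)(q-3)(q-12)/768$.
\end{proposition}

\subsection{The $7$-dimensional module}
Let $\mathbf G$ be the simple algebraic group of type $G_2$ over
$\overline\F_3$. Let $V$ be its $7$-dimensional module, with a basis
$e_0,\dots,e_6$ of weight vectors defined over $\F_3$ and listed in the order of
their weights. Thus $e_3$ has weight $0$, and $e_i$ and $e_{6-i}$ have opposite
weights. The set $\Omega$ is embedded $G$-equivariantly in $\mathbb P(V)$ by
$$P(\infty)=e_6,\qquad P(a,b,c)=(1,a,b,c,p_4,p_5,p_6);$$
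see \cite{Ti}, or \cite[Section~3]{Ba} for the same set with other parameters
and signs. Here $H$ is diagonal, $P(u')u=P(u'u)$ for $u,u'\in U$, and $t$ acts
up to sign as
$$(X_0,\dots,X_6)\mapsto(X_6,-X_5,-X_4,-X_3,-X_2,-X_1,X_0).$$

For $v=0g\in\Omega$ put $V_v=\gen{e_0,e_1,e_2,e_3}g$. Then
$V_\infty=\gen{e_3,e_4,e_5,e_6}$. Both sides of $P(u')u=P(u'u)$ are polynomials
of degree less than $q$ in the coordinates of $u'$, so we may differentiate this
identity at $u'=1$. (Of course, $\theta$th powers have derivative $0$.) This
shows that $V_u$ is spanned by $P(u)$ and the partial derivatives of $P$ at
$u=(a,b,c)$, and that
\begin{equation}\label{e3}
e_3u=\frac{\partial P}{\partial c}(u)\in e_3-ae_4+be_5+\gen{e_6}.
\end{equation}

The quadratic form $Q=X_1X_5+X_2X_4$ and the line $\gen{e_3}$ are invariant
under $\gen{H,t}$. Transporting them by $G$, we obtain for each $2$-subset
$\{v,w\}$ of $\Omega$ a quadratic form $Q_{vw}$ and a line
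$E_{vw}\subseteq V_v\cap V_w$.

\begin{lemma}\label{tangent}
If $\{v,w,w'\}$ is special, then $Q_{ww'}$ vanishes at $P(v)$, and its
differential at $P(v)$ vanishes on $E_{vw}$ and $E_{vw'}$. If the triangle is
not singular, then this differential is not identically zero on $V_v$.
\end{lemma}

\begin{proof}
We may assume that $w=\infty$, $w'=0$ and $v=(a,b,c)\in S$. Put
$$R=Q\circ P=-ac^\theta+a^{\theta+1}b^\theta-a^{\theta+3}b-a^2b^2+b^{\theta+1}
-a^{2\theta+4}.$$
Since $\partial R/\partial c=0$, the differential vanishes on
$E_{vw}=\gen{e_3v}$ by \eqref{e3}. By symmetry it also vanishes on $E_{vw'}$.

If $v\in Z$, then $R(v)=0$ and $\partial R/\partial a=-c^\theta\ne0$. Otherwise,
using $H$, we may assume that $v=s(1,\xi)$. Then $b=\xi^\theta$ and
$c^\theta=b^{\theta+1}+b^\theta-b^2-b-1$, so that $R(v)=0$. Moreover,
$$\partial R/\partial b=b^\theta+b-1=(b+1)^\theta+(b+1).$$
As $\theta-1$ is even and $-1$ is a nonsquare, this vanishes only if $\xi=-1$,
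which is the singular case.
\end{proof}

\subsection{The flag variety}
Call $v\in\Omega$ an \emph{apex} of a triangle $\{w_1,w_2,w_3\}$ if the three
sets $\{v,w_i,w_j\}$ are nonsingular special triangles and
$$V_v=\gen{P(v)}\oplus E_{vw_1}\oplus E_{vw_2}\oplus E_{vw_3}.$$

\begin{lemma}\label{bezout}
A triangle has at most $768$ apexes.
\end{lemma}

\begin{proof}
Let $Q_1=Q_{w_2w_3}$, $Q_2=Q_{w_3w_1}$ and $Q_3=Q_{w_1w_2}$, and let $v$ be an
apex. By Lemma~\ref{tangent}, each $Q_i$ vanishes at $P(v)$, and its
differential there vanishes on $E_{vw_j}$ precisely when $j\ne i$. So these
three differentials are independent on $V_v/\gen{P(v)}$.

We recall some standard facts (compare \cite[Sections~12.4 and 13.4]{Ca}). Let
$\mathcal B$ be the $6$-dimensional flag variety of $\mathbf G$, and let
$\pi\colon\mathcal B\to\mathbb P(V)$ be the natural map. Let $\sigma$ be the
special isogeny of $\mathbf G$. It sends long root groups isomorphically to
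short ones, and short root groups to long ones by cubing the parameter. Its
square is the Frobenius map of $\F_3$. Let $\phi$ be the $\theta$th power map.
Both $\sigma$ and $\phi$ act on $\mathcal B$. They agree on $G$, and hence on
$\Omega=B\backslash G\subseteq\mathcal B$. If $\varpi_1$ and $\varpi_2$ are the
highest short and long roots, viewed as divisor classes on $\mathcal B$, then
the hyperplane class pulls back to $\varpi_1$ under $\pi$ and to $\varpi_2$
under $\pi\circ\sigma$.

The short root spaces generate an ideal of the Lie algebra of $\mathbf G$. This
ideal determines a $3$-dimensional subspace $\mathfrak s_v$ of the tangent space
at each $v\in\mathcal B$. By the above description of $\sigma$, its differential
at $v$ has kernel $\mathfrak s_v$ and image $\mathfrak s_{\sigma(v)}$. For
$v\in\Omega$, the differential of $\pi$ maps $\mathfrak s_v$ isomorphically onto
$V_v/\gen{P(v)}$. Indeed, at $v=0$ the three relevant short root vectors send
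$e_0$ to multiples of $e_1,e_2,e_3$. These multiples are nonzero, since the
corresponding Cartan integers $1,1,2$ are prime to $3$.

Let $Q_i'$ be obtained from $Q_i$ by raising its coefficients to the power
$\theta$. Consider the six equations
\begin{equation}\label{six}
Q_i\circ\pi=0,\qquad Q_i'\circ\pi\circ\sigma=0\qquad(i=1,2,3)
\end{equation}
on $\mathcal B$. At an apex $v$ the first three hold, and their differentials
are independent on $\mathfrak s_v$. Apply the field automorphism $\phi$ to this
statement. We find that the $Q_i'\circ\pi$ vanish at $\phi(v)=\sigma(v)$, with
differentials that are independent on $\mathfrak s_{\sigma(v)}$. Hence the last
three equations hold at $v$, and their differentials are independent and vanish
on $\mathfrak s_v$. So all six differentials are independent, and $v$ is an
isolated solution of \eqref{six}.

The classes $2\varpi_1$ and $2\varpi_2$ are globally generated, so the number of
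isolated solutions is at most the intersection number
$(2\varpi_1)^3(2\varpi_2)^3$ \cite[Section~12.2]{Fu}. The leading term of Weyl's
dimension formula gives
$$(m\varpi_1+n\varpi_2)^6=\frac{6!}{120}\,mn(m+n)(m+2n)(m+3n)(2m+3n).$$
The coefficient of $m^3n^3$ is $240=\binom63\cdot12$. Thus
$\varpi_1^3\varpi_2^3=12$, and the bound is $64\cdot12=768$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{dense}]
Let $(s,s')$ be as in Lemma~\ref{counting}(iii). By \eqref{e3}, $\infty$ is an
apex of $\{0,s,s'\}$. By $2$-transitivity there are at least
$(q^3+1)q^3(q-1)(q-3)(q-12)$ quadruples $(v,w_1,w_2,w_3)$ in which $v$ is an
apex of $\{w_1,w_2,w_3\}$. Each such triangle is closed, by Lemma~\ref{special}
and \eqref{tetra}. There are $(q^3+1)q^3|D|$ ordered closed triangles, and
Lemma~\ref{bezout} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C} for $q\ge3^{11}$]
Here $\delta_*<1/3000$, whereas $\delta(J)>1/769$ by Proposition~\ref{dense}. By
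Proposition~\ref{crit}, $J^0$ maps isomorphically onto $G$, so that
$J=J^0\times K$. We have $|K|\le2$ by Lemma~\ref{perfect}. Equality holds, since
there is a homomorphism $J\to\{\pm1\}$ that kills $U$ and $t$ and sends $h$ to
$-1$. By Lemma~\ref{perfect}, imposing \eqref{S2} leaves $G$.
\end{proof}

\section{Small fields}\label{small}

For $q\le3^9$ we add Steinberg relations, one at a time, until $\delta$ reaches
$\delta_*$. Let $q_0$ be the size of the largest proper subfield of $\F_q$.

\begin{lemma}\label{growth}
Let $\Gamma=\Gamma^0$ be a cover with trivial center and $\delta<1-3/q$. Suppose
that
$$\varepsilon:=\Big(\frac{3\beta^2}{q^2\delta(1-\delta-3/q)}\Big)^{1/2}<1 .$$
Then there is a Steinberg relation whose addition multiplies $\delta$ by at
least
$$1+\frac{(1-\varepsilon)(1-2/q)}{q_0-1}.$$
\end{lemma}

\begin{proof}
1. \emph{Choice of a triangle.}
For distinct points $v_0,v_1,v_2$, let $W(v_0,v_1,v_2)$ be the set of $w$ such
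that $\{v_2,v_0,w\}$ is a special triangle and $\{v_2,v_1,w\}$ is a closed one.
Then $|W(u,0,\infty)|=(T1_D)(u)$. The function $T1_D$ has mean
$m=(q^2-1)\delta$, and by Lemma~\ref{eigen}
$$\sum_{u\ne1}\big(|W(u,0,\infty)|-m\big)^2\le(q\beta-1)^2\delta q^3 .$$
Say that a triangle is \emph{thin} at one of its vertices if some element of $G$
sends that vertex to $\infty$ and the other two into $U'$. For at least
$q^3(1-\delta-3/q)$ elements $u$, the triangle $\{u,0,\infty\}$ is neither
closed nor thin at any vertex.

Average over all ordered triples of this kind. For one of them, say
$(v_0,v_1,v_2)$, the sum of $(|W|-m)^2$ over its three cyclic rotations is at
most $3(q\beta-1)^2\delta/(1-\delta-3/q)$. This is at most $\varepsilon^2m^2$,
since $q\beta-1\le\beta(q^2-1)/q$. Hence, with subscripts modulo $3$,
\begin{equation}\label{manyW}
|W(v_i,v_{i+1},v_{i+2})|\ge(1-\varepsilon)m\quad\text{for all }i .
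\end{equation}

2. \emph{Choice of an edge.}
Lift the periodic path $\dots,v_0,v_1,v_2,v_0,\dots$ to a path
$(\tilde v_i)_{i\in\mathbb Z}$ in $\tilde\Omega$. There is an element
$1\ne\kappa\in K$ such that $\tilde v_{i+3}=\tilde v_i\kappa$ for all $i$. Let
$H_i\cong\F_q^*$ be the stabilizer in $\Gamma$ of the ordered edge
$(\tilde v_i,\tilde v_{i+1})$. We claim that $|C_{H_i}(\kappa)|\le q_0-1$ for
some $i$.

Suppose not, and fix $i$. After conjugating we may assume that $\tilde v_i=B$,
$\tilde v_{i-1}=Bt$ and $\tilde v_{i+1}=Btu$. Here $u\notin U'$, as the triangle
is not thin. Then $C_\Gamma(\kappa)$ contains elements $h(\lambda)$ and
$h(\lambda')^u$ such that neither $\lambda$ nor $\lambda'$ lies in a proper
subfield. In $B/U'\cong\mathrm{AGL}(1,q)$ these are nontrivial dilations with
different centers, so their commutator is in $U\setminus U'$. Since $h(\lambda)$
is irreducible on the Frattini quotient $U/U'$, it follows that $\kappa$
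centralizes $U$. Applying this to two consecutive values of $i$, we see that
$\kappa$ centralizes a conjugate of $\gen{U,U^t}=\Gamma$. This contradicts
$Z(\Gamma)=1$.

\smallskip
3. \emph{The new closed triangles.}
We may now assume that $|C_{H_0}(\kappa)|\le q_0-1$. For $w\ne v_0,v_1$, the
lift of the path $v_0,v_1,w,v_0$ that starts at $\tilde v_0$ ends at
$\tilde v_0\kappa(w)$ for some $\kappa(w)\in K$. The triangle $\{v_0,v_1,w\}$ is
closed if and only if $\kappa(w)=1$. Also $\kappa(wk)=\kappa(w)^k$ for
$k\in H_0$.

If $w\in W=W(v_0,v_1,v_2)$, then $\kappa(w)=\kappa$, because $\{v_2,v_0,w\}$ and
$\{v_2,v_1,w\}$ are closed. Hence there are at least $(q-1)/(q_0-1)$ pairwise
disjoint sets $Wk$, and on each of them $\kappa(w)$ is a conjugate of $\kappa$.
None of the corresponding triangles is closed, but all of them become closed
when we impose the Steinberg relation belonging to $(v_0,v_1,v_2)$, which kills
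$\kappa$. By \eqref{manyW}, $|D|$ increases by at least
$$\frac{(1-\varepsilon)(q^2-1)(q-1)\delta}{q_0-1}\ge
\frac{(1-\varepsilon)(1-2/q)}{q_0-1}\,|D|.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C} for $q\le3^9$]
Let $J_0$ be obtained from $J$ by imposing \eqref{S2}. We define $J_{i+1}$ by
adding one Steinberg relation to $J_i$. Each $J_i$ is perfect, so the cover
$\Gamma_i=J_i/Z(J_i)$ has trivial center. Moreover, $\Gamma_{i+1}$ is a quotient
of $\Gamma_i$ in which the new relation holds. We stop as soon as
$\delta(\Gamma_i)\ge\delta_*$. At that point $\Gamma_i\cong G$ by
Proposition~\ref{crit}, and then $J_i\cong G$ since the Schur multiplier is
trivial.

\smallskip\noindent{\bf Case $q=3^5$, $3^7$ or $3^9$.}
We apply Lemma~\ref{growth} to $\Gamma_i$. Initially
$\delta\ge(q^2-1)/q^3$ by Lemma~\ref{special}, and $\delta\ge(1-16/q)/768$ by
Proposition~\ref{dense}. In each row of Table~\ref{steps}, the bounds for
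$\varepsilon$ and for the factor are valid whenever $\delta$ lies between the
starting value and $\delta_*$. The table shows that at most $13$, $6$ and $3$
relations are added, respectively.

\begin{table}[ht]
\caption{Growth of $\delta$}\label{steps}
\begin{tabular}{|c|c|c|c|c|c|c|c|}\hline
$q$&$q_0$&$\delta_*\le$&start: $\delta\ge$&$\varepsilon\le$&factor $\ge$&steps&
end: $\delta\ge$\\ \hline\hline
$3^5$&$3$&$1/35$&$1/244$&$0.77$&$1.11$&$6$&$1/131$\\
$3^5$&$3$&$1/35$&$1/131$&$0.57$&$1.21$&$7$&$1/35$\\
$3^7$&$3$&$1/161$&$1/774$&$0.30$&$1.34$&$6$&$1/161$\\
$3^9$&$27$&$1/714$&$1/769$&$0.07$&$1.035$&$3$&$1/714$\\ \hline
\end{tabular}
\end{table}

\smallskip\noindent{\bf Case $q=27$.}
Here $\delta_*=7/47$. We first count the $u$ for which $\{\infty,0,u\}$ has a
nontrivial stabilizer in $G$. Such a stabilizer contains an element of order $2$
or $3$. There are $q-1$ choices of $u$ for which an involution fixes all three
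points. There are $q-1$ involutions interchanging two given points, and each
fixes $q+1$ points, so each of the three transpositions accounts for at most
$q^2-1$ choices. Of the $(q^3+1)(q^2-1)$ elements of order $3$, exactly $q^2-1$
send $\infty$ to $0$. In all there are fewer than $5q^2$ such $u$.

Since $7/47+5/27<1$, as long as $\delta<\delta_*$ there is a triangle that is
not closed and has trivial stabilizer. Imposing its Steinberg relation adds at
least $6(q-1)=156$ elements to $D$. Initially $|D|\ge728$, and
$728+15\cdot156>\frac7{47}\cdot27^3$. So at most $15$ relations are added.
\end{proof}

\section{The presentations}\label{count}

\begin{proof}[Proof of Theorem~\ref{B}{\rm(a)}]
By Theorem~\ref{C} and Proposition~\ref{Bprop}, the following is a presentation
of $G$.

\smallskip\noindent{\bf Generators:} $x,h,t$.

\smallskip\noindent{\bf Relations:}
\begin{enumerate}
\item[(i)] The relations for $B$ in Section~\ref{borel}.
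\item[(ii)] $t^2=1$, \ $h^t=h^{-1}$.
\item[(iii)] The relations \eqref{S1} and \eqref{S2}.
\item[(iv)] If $q\le3^9$, the Steinberg relations added in Section~\ref{small}.
\end{enumerate}
\smallskip

Elements of $U$ are written in normal form and elements of $H$ as powers of $h$,
so the bit-length is $O(\log q)$. The relations are counted in
Table~\ref{total}.
\end{proof}

\begin{table}[ht]
\caption{Upper bounds for the numbers of relations}\label{total}
\begin{tabular}{|c||c|c|c|c|c|}\hline
$q$&$3^3$&$3^5$&$3^7$&$3^9$&$\ge3^{11}$\\ \hline\hline
(i)&18&20&22&23&23\\
(ii) and (iii)&4&4&4&4&4\\
(iv)&15&13&6&3&0\\ \hline
total&37&37&32&30&27\\ \hline
\end{tabular}
\end{table}

\begin{proof}[Proof of Theorem~\ref{B}{\rm(b)}]
We remove the large powers of $h$ by the method that \cite{GKKL1} uses for the
other groups of rank $1$. Delete the relation $h^{q-1}=1$. Replace $h^k$, $h^l$,
$h(\zeta\pm1)$, $h(\zeta^2-\zeta-1)$, and the elements of $H$ occurring in (iii)
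and (iv), by new generators $h_1,h_2,\dots$. There are boundedly many of these.
For all $g,g'\in\{h,h_1,h_2,\dots\}$ add the following relations.
\begin{enumerate}
\item[(v)] $[g,g']=1$ and $g^t=g^{-1}$.
\item[(vi)] Each of $x^g$, $y^g$, $z^g$ equals its normal form.
\item[(vii)] $g$ equals a product of boundedly many normal forms and copies of
$t$.
\end{enumerate}
Expressions as in (vii) exist in $G$: conjugating \eqref{S1} by $h(\lambda)$
gives one for $h(\lambda^{-2})$, and \eqref{S2} gives one for $h(-1)$. By
\eqref{horner} the new presentation has word length $O(\log q)$. Let $\hat G$ be
the group it defines, let $\hat H=\gen{h,h_1,h_2,\dots}$, and let $C$ be the
kernel of $\hat H\to H$.

Steps 1--3 of the proof of Proposition~\ref{Bprop} apply in $\gen{x,\hat H}$,
with the subscripts of the $x_\lambda$ taken in the abelian group $\hat H$.
Indeed, (vi) ensures that $\hat H$ normalizes each of the three layers in turn,
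and it then acts on that layer through its image in $H$. So $\gen{x^{\hat H}}$
maps isomorphically onto $U$, and we identify the two groups.

It follows that $C$ centralizes $U$. By (v) it also centralizes $U^t$. By
\eqref{S1} and (vii), $\hat G=\gen{U,U^t}$. Hence $C$ is central, and it has
exponent at most $2$ since $t$ inverts it. The group $\hat G/C$ satisfies the
presentation in (a), so it is $G$. Finally, $\hat G$ is generated by
$3$-elements and its abelianization is a quotient of $C$. Thus $\hat G$ is
perfect, and $C=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
For the groups other than $\Ree(q)$, including
$\Ree(3)'\cong\mathrm{PSL}(2,8)$, the first assertion is proved in \cite{GKKL3}.
For the simple Ree groups it follows from Theorem~\ref{B}(a). All of these
groups have $2$ generators \cite{St1}. By \cite[Lemma~2.1]{GKKL1}, a
$2$-generator finite group that has a presentation with $r$ relations also has
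one with $2$ generators and $r+2$ relations.
\end{proof}

\section{Concluding remarks}

\noindent{\bf 1.} For $q\ge3^{11}$ the $27$ relations are explicit once $\zeta$
has been chosen, although writing them down requires five discrete logarithms.
For the four smaller fields, Section~\ref{small} proves only that suitable
additional relations exist.

\smallskip\noindent{\bf 2.} We do not know whether \eqref{S1} and \eqref{S2}
suffice for those four fields. For $q=3^9$ this would follow if $768$ could be
replaced by $714$ in Lemma~\ref{bezout}. We have not tried to subtract
degenerate solutions of \eqref{six}.

\smallskip\noindent{\bf 3.} For large $q$, all but four of our relations are
spent on the Borel subgroup. By Theorem~\ref{C}, any presentation of $B$ with
$r$ relations gives one of $\Ree(q)$ with $r+4$ relations when $q\ge3^{11}$.

\end{document}
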